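\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mD}{\mathbb{D}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mX}{\mathfrak{X}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\J}{\mathrm{J}}
\newcommand{\Om}{\Omega}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\p}{\partial}
\newcommand{\sub}{\subseteq}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ins}{ins}
\DeclareMathOperator{\out}{out}
\DeclareMathOperator{\ch}{ch}

\numberwithin{equation}{section}

\begin{document}

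\title[The sharp constant in John's injectivity theorem]{The sharp constant in John's planar injectivity theorem through constrained optimisation in $L^\infty$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
F.\ John proved in the 1960s that a local homeomorphism of a disc which stretches all lengths by factors between $m$ and $M$ is injective, provided that $M/m$ is close enough to $1$. The best constant was known to lie between $1.55$ and $2$. We prove that for planar maps it equals $2$, and that injectivity still holds when $M=2m$. Equivalently, the rigidity constant of a disc or a half-plane in the sense of Gehring is $\sqrt2$. We treat self-contact as a constrained minimisation problem in $L^\infty$ and bound its value from below by means of singular measures, modelled on the Kuhn-Tucker multipliers of the extremal map.
\end{abstract}

\maketitle

\tableofcontents

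\section{Introduction} \label{Section1}

A deformation of an elastic body may have small strain everywhere and still carry two distant material points to the same place. A thin rod bent into a ring is the usual example. In his work on finite strain \cite{J0,J1,J2}, F.\ John discovered that bulky bodies behave differently: a ball cannot be made to overlap itself unless the strain exceeds a universal threshold somewhere. The purpose of this paper is to find that threshold in two dimensions.

The problem is stated as follows. Let $\Om\sub\R^2\cong\C$ be a domain and let $0<m\leq M$. A map $f:\Om\to\C$ is called an \emph{$(m,M)$-isometry} if every point of $\Om$ has a neighbourhood in which
\begin{equation} \label{1.1}
m|x-y|\,\leq\,|f(x)-f(y)|\,\leq\,M|x-y|.
\end{equation}
For $C^1$ maps this says that both singular values of the gradient $\mathrm Df$ lie in $[m,M]$. One asks for the number
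\begin{equation} \label{1.2}
\J(\Om)\,:=\,\inf\Big\{\frac Mm\ :\ \text{some $(m,M)$-isometry of $\Om$ is not injective}\Big\}.
\end{equation}
In geometric function theory the normalisation $m=1/M$ is customary, and the corresponding quantity is the rigidity constant $L(\Om)=\sqrt{\J(\Om)}$.

For the unit disc $\mD$, John \cite{J2} proved that $\J(\mD)\geq\sqrt2$, and Gevirtz \cite{Gv} raised the bound to $(1+\sqrt2)^{1/2}=1.553\ldots$ In the other direction, the angular stretchings
\begin{equation} \label{1.3}
F_k(re^{i\theta})\,:=\,re^{ik\theta},
\end{equation}
centred at a boundary point, give the classical bound $\J(\mD)\leq2$. The qualitative theory is well understood. Martio and Sarvas \cite{MS} showed that $\J>1$ for uniform domains, and Gehring \cite{G1} showed that a simply connected proper subdomain of the plane has $\J>1$ exactly when it is a quasidisc. The value of $L$ for a disc or a half-plane is left open in \cite{G2,GH}, the expected answer being $\sqrt2$. We are not aware of any lower bound better than that of Gevirtz.

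Here we prove that, if $\Om$ is a disc or a half-plane, then
\begin{equation} \label{1.4}
\J(\Om)\,=\,2, \qquad\text{that is,}\qquad L(\Om)\,=\,\sqrt2 .
\end{equation}
More precisely, every $(m,M)$-isometry of $\Om$ with $M\leq2m$ satisfies
\[
|f(x)-f(y)|\,>\,\frac{2m-M}{3}\,|x-y|\qquad\text{for all }x\neq y\text{ in }\Om.
\]
In mechanical terms, a disc whose principal stretches stay within $[1-\varepsilon,1+\varepsilon]$ cannot penetrate itself if $\varepsilon\leq1/3$, and it can if $\varepsilon>1/3$.

Our approach comes from the Calculus of Variations in $L^\infty$, which goes back to Aronsson \cite{Ar}; see \cite{AK} for an account of the vectorial theory. We take from the work of Katzourakis \cite{K} on optical tomography the idea of posing the question as the minimisation of a supremum under equality and unilateral constraints, with Kuhn-Tucker multipliers sought among Radon measures. (For related objects in the theory of $\infty$-harmonic maps, see Moser \cite{Mo}.) Call a continuous map \emph{locally expanding} if every point has a neighbourhood in which $|f(x)-f(y)|\geq|x-y|$. Then $\J(\Om)$ is the infimum of
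\[
\E_\infty(f)\,:=\,\|\mathrm Df\|_{L^\infty(\Om)},
\]
where matrices carry the operator norm, over the class
\[
\mX(\Om)\,:=\,\left\{f\in W^{1,\infty}_{\rm loc}(\Om;\C)\ :\
\begin{array}{l}
f\text{ is locally expanding, and}\\
f(a)=f(b)\text{ for some }a\neq b
\end{array}\right\}.
\]

The expected extremal is the map $F_2$ on the upper half-plane, which identifies the boundary points $\pm1$. Its multipliers can be written down. Let $\mu=\pi^{-1}\mathrm d\theta$ on the unit semicircle and $\nu=2\pi^{-1}\mathrm dr\,\mathrm d\theta$ on the unit half-disc. An integration by parts gives
\begin{equation} \label{1.5}
\int\p_\theta\phi\cdot ie^{2i\theta}\dd\mu\,-\int\p_r\phi\cdot e^{2i\theta}\dd\nu\,=\,\frac1\pi\big(\phi(-1)-\phi(1)\big)\cdot i
\end{equation}
for all $\phi\in C^1(\C;\C)$, the dot being the Euclidean inner product. This is the Kuhn-Tucker equation of the problem. The multiplier $\mu$ of the cost is a probability measure on a convex arc. The multiplier $\nu$ of the unilateral constraint is spread over segments joining the boundary to that arc, and its mass is the expected value $2$.

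In \cite{K} the multipliers arise as limits from $L^p$ problems and express necessary conditions. Our class $\mX(\Om)$ is not convex, so a first order condition such as \eqref{1.5} does not prove minimality. We therefore do not pass through $L^p$. Instead we construct, for \emph{every} competitor $f$, an arc and a family of segments of the kind that appear in \eqref{1.5}, adapted to the hole which $f$ encloses when it first touches itself. An arc in tension held by compressed spokes is familiar from Michell's optimal frames \cite{Mic}. The same pattern underlies Milnor's lower bound for the distortion of a map of a spherical cap \cite{Mil}; the isoperimetric problem raised in that paper was recently solved by Petrunin \cite{P}. In Milnor's argument the arc is a circle and the spokes have a common centre. Here the spokes start from varying boundary points, and the main task is to choose their lengths and directions.

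The paper is arranged as follows. Section \ref{Section2} contains an inequality for families of discs attached to a convex curve (Theorem \ref{th1}). In Section \ref{Section3} we describe a locally expanding map at its first self-contact (Theorem \ref{th2}). In Section \ref{Section4} we combine the two to construct the multiplier (Theorem \ref{th6}). In Section \ref{Section5} we deduce \eqref{1.4} (Theorem \ref{th10}), and also that no simply connected proper subdomain of the plane is more rigid than the disc (Corollary \ref{cor11}). The arguments are planar, and we do not determine John's constant for balls of dimension three or more.

\section{Families of discs along a convex curve} \label{Section2}

This section provides the inequality which produces the constant $2$. We write $\mL^n$ for Lebesgue measure and $\len$ for the length of a path. The support function of a compact set $E\sub\C$ is
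\[
h_E(\theta)\,:=\,\max_{z\in E}\,z\cdot e^{i\theta}.
\]
By Cauchy's formula, $\int_0^{2\pi}h_E\dd\theta$ is the perimeter of $\conv E$, a segment being counted twice. The length of a closed curve is at least the perimeter of its convex hull.

Let $P\sub\C$ be a compact convex set with interior points and perimeter $\ell$. Let $\ga:[0,\ell]\to\p P$ be an anticlockwise parametrisation by arc length. Then
\[
\ga'(s)\,=\,ie^{i\Theta(s)}\qquad\text{for a.e. }s,
\]
where the angle $\Theta:(0,\ell)\to\R$ of the outer normal is bounded and non-decreasing. For $c\in\R$ and $|\psi|<\pi/2$ we set
\begin{equation} \label{2.1}
\left\{\ \
\begin{aligned}
t_c(s)\,&:=\,\max\big\{-\tfrac\pi2,\ \min\{\Theta(s)-c,\ \tfrac\pi2\}\big\},\\
d_c(s)\,&:=\,-\int_0^s\sin t_c(\sigma)\dd\sigma,\\
s_c(\psi)\,&:=\,\mL^1\big(\{s\in(0,\ell):\Theta(s)<c+\psi\}\big).
\end{aligned}
\right.
\end{equation}
If $0<s_c(\psi)<\ell$, then $e^{i(c+\psi)}$ is an outer normal to $P$ at $\ga(s_c(\psi))$, and $\Theta$ is not constant in any neighbourhood of $s_c(\psi)$.

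\begin{theorem}[The angle doubling inequality] \label{th1}
Let $x:[0,\ell]\to\C$ be $1$-Lipschitz, let $c\in\R$, and let $d$ differ from $d_c$ by a constant. Then
\begin{equation} \label{2.2}
\begin{split}
\int_0^{2\pi}\max_{s\in[0,\ell]}&\Big(x(s)\cdot e^{i\theta}+d(s)\Big)\dd\theta\\
&\leq\,2\int_{-\pi/2}^{\pi/2}\Big(\ga(s_c(\psi))\cdot e^{i(c+2\psi)}+d(s_c(\psi))\Big)\dd\psi.
\end{split}
\end{equation}
\end{theorem}

When $d\geq0$, the left hand side is the perimeter of the convex hull of the discs with centres $x(s)$ and radii $d(s)$. The first half of the proof compares it with the case of collinear centres. This is an elementary instance of the monotonicity of such perimeters under contractions, for which see \cite{Al,BC}.

\begin{proof}
We write $t=t_c$ and show that the left hand side is at most, and the right hand side is equal to,
\[
Q\,:=\,2\pi d(0)+\int_0^\ell\Big(2\cos t(s)-\big(\pi-2t(s)\big)\sin t(s)\Big)\dd s.
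\]
For each $\theta$ we have
\begin{equation} \label{2.3}
\max_{s}\Big(x(s)\cdot e^{i\theta}+d(s)\Big)\leq\,x(0)\cdot e^{i\theta}+d(0)+\int_0^\ell\Big(x'(s)\cdot e^{i\theta}-\sin t(s)\Big)^{\!+}\dd s.
\end{equation}
For fixed $t\in[-\pi/2,\pi/2]$, the function $r\mapsto\int_0^{2\pi}(r\sin\theta-\sin t)^+\dd\theta$ is even and convex, hence non-decreasing for $r\geq0$. Since $|x'|\leq1$, for a.e.\ $s$ this gives
\[
\int_0^{2\pi}\big(x'\cdot e^{i\theta}-\sin t\big)^+\dd\theta\,\leq\int_t^{\pi-t}(\sin\theta-\sin t)\dd\theta\,=\,2\cos t-(\pi-2t)\sin t.
\]
Integrating \eqref{2.3} in $\theta$, we see that the left hand side of \eqref{2.2} is at most $Q$.

Next, since $\Theta$ is monotone,
\[
\ga(s_c(\psi))=\ga(0)+\int_{\{\Theta<c+\psi\}}ie^{i\Theta}\dd s,\qquad
d(s_c(\psi))=d(0)-\int_{\{\Theta<c+\psi\}}\sin t\dd s.
\]
Moreover, $ie^{i\Theta}\cdot e^{i(c+2\psi)}=\sin(2\psi+c-\Theta)$, and $e^{2i\psi}$ has integral zero over $(-\pi/2,\pi/2)$. By Fubini's theorem, the right hand side of \eqref{2.2} equals
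\[
2\pi d(0)+2\int_0^\ell\int_{t(s)}^{\pi/2}\Big(\sin\big(2\psi+c-\Theta(s)\big)-\sin t(s)\Big)\dd\psi\dd s.
\]
This is $Q$, because
\[
\int_{t}^{\pi/2}\sin(2\psi+c-\Theta)\dd\psi\,=\,\cos t.
\]
Indeed, if $t=\Theta-c$ the integral is $\frac12(\cos t-\cos(\pi-t))$. If $t=\pi/2$ the interval of integration is a point, and if $t=-\pi/2$ it is a full period; in these two cases both sides vanish.
\end{proof}

\section{The geometry of the first self-contact} \label{Section3}

We now turn to the constraints. By invariance of domain, a locally expanding map is a local homeomorphism, and its local inverses are $1$-Lipschitz. Throughout this section we assume that
\begin{equation} \label{3.1}
\left\{\ \
\begin{array}{l}
f\text{ is locally expanding on a neighbourhood of }\overline\mD,\\
f\text{ is injective on }\mD\text{ but not on }\overline\mD.
\end{array}
\right.
\end{equation}
We set $U:=f(\mD)$ and $g:=(f|_\mD)^{-1}$. The map $g:U\to\mD$ is locally $1$-Lipschitz, so it increases neither lengths of paths nor areas. Note that
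\begin{equation} \label{3.2}
f(\p\mD)\cap U\,=\,\emptyset.
\end{equation}
Indeed, if $f(y)=f(z)$ with $y\in\p\mD$ and $z\in\mD$, then the points of $\mD$ near $y$ would share their images with points near $z$.

Hence any two distinct points of $\overline\mD$ with the same image lie on $\p\mD$. By local injectivity, such pairs form a compact set. We fix one of them, $\{a,b\}$, for which $|a-b|$ is least.

\begin{theorem}[Structure of the first self-contact] \label{th2}
Assume \eqref{3.1} and suppose that
\begin{equation} \label{3.3}
\len f([a,b])\,\leq\,2|a-b|.
\end{equation}
Then $a$ and $b$ are not antipodal. Let $A$ be the shorter closed arc of $\p\mD$ between them and let $A^\circ:=A\setminus\{a,b\}$. The set $P:=\conv f(A)$ has interior points. Further, after possibly exchanging $a$ and $b$, there exist an anticlockwise arc length parametrisation $\ga:[0,\ell]\to\p P$, a closed set $T\sub[0,\ell]$ containing $0$ and $\ell$, and a $1$-Lipschitz map $x:[0,\ell]\to\C$ with the following properties.

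\smallskip

\noindent{\rm(A)} We have $x(0)=a$, $x(\ell)=b$, and $x(s)\in A^\circ$ for $s\in T\cap(0,\ell)$. The curve $\ga$ is affine on each component of $[0,\ell]\setminus T$.

\smallskip

\noindent{\rm(B)} For every arc $C\sub\overline\mD$ joining $a$ to $b$, the inequality
\begin{equation} \label{3.4}
h_{f(C)}(\theta)\,\geq\,\ga(s)\cdot e^{i\theta}+\dist(x(s),C)
\end{equation}
holds for all $\theta$ if $s\in\{0,\ell\}$. It also holds if $s\in T\cap(0,\ell)$ and the ray $\{\ga(s)+re^{i\theta}:r>0\}$ does not meet $P$.
\end{theorem}

The proof is divided into three lemmas, all under the hypotheses of the theorem. The bounded and unbounded components of the complement of a Jordan curve $K$ are denoted by $\ins K$ and $\out K$. A \emph{crosscut} of a Jordan domain is an open simple arc in the domain with two distinct endpoints on the boundary. It divides the domain into two Jordan domains.

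\begin{lemma}[The hole] \label{le3}
The points $a,b$ are not antipodal, $K:=f(A)$ is a Jordan curve, and $P=\conv K$ has perimeter $\ell<4$. Moreover $U\sub\out K$, and for every $y\in A^\circ$ and every sufficiently small open disc $N$ centred at $y$ we have
\begin{equation} \label{3.5}
f(N\cap\mD)=f(N)\cap\out K,\qquad f(N\setminus\overline\mD)=f(N)\cap\ins K.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{3.1}--\eqref{3.3}, $\Gamma:=f([a,b])$ is a Jordan curve of length at most $4$. The isoperimetric inequality gives $\mL^2(\ins\Gamma)\leq4/\pi<\pi/2$. The two components of $\mD\setminus[a,b]$ have connected images which miss $\Gamma$. Since $U$ is open and meets $\Gamma$, it meets both $\ins\Gamma$ and $\out\Gamma$. So one component is mapped into $\ins\Gamma$, and its area is less than $\pi/2$. Thus $|a-b|<2$, and this component is the one bounded by $A$. It follows that $K\sub\conv\Gamma$ and $\ell\leq2|a-b|<4$.

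By the minimality of $|a-b|$, the only points of $A$ identified by $f$ are $a$ and $b$. Hence $K$ is a Jordan curve. The set $U$ is connected and misses $K$, and $\mL^2(U)\geq\pi>4/\pi\geq\mL^2(P)$. Therefore $U\sub\out K$.

Let $y\in A^\circ$ and let $N_0$ be an open disc centred at $y$ on which $f$ is injective. The compact set $f(A\setminus N_0)$ does not contain $f(y)$. So $f(N)\cap K=f(N\cap\p\mD)$ for small $N$. The connected set $f(N\setminus\overline\mD)$ then misses $K$. As $f(N)$ is open, it meets $\ins K$, whereas $f(N\cap\mD)\sub\out K$. This proves \eqref{3.5}.
\end{proof}

The next lemma supplies the segments which take the place of the radii in \eqref{1.5}.

\begin{lemma}[Rays from the hole] \label{le4}
Let $C\sub\overline\mD$ be an arc joining $a$ to $b$. If $y\in A^\circ$ and the ray $R(r):=f(y)+re^{i\theta}$, $r>0$, does not meet $P$, then
\[
h_{f(C)}(\theta)\,\geq\,f(y)\cdot e^{i\theta}+\dist(y,C).
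\]
In addition, $h_{f(C)}\geq h_P$ everywhere.
\end{lemma}

\begin{proof}
The ray lies in $\out K$. By \eqref{3.5}, $R(r)\in U$ for small $r$, and $g(R(r))\to y$ as $r\to0$. Let $(0,r^*)$ be the maximal interval on which $R(r)\in U$; it is bounded because $U$ is. The path $g\circ R$ is $1$-Lipschitz on this interval, and has a limit $y^*\in\p\mD$ as $r\to r^*$. Since $f(y^*)=R(r^*)\notin P$, we have $y^*\notin A$. So $g\circ R$ is a crosscut of $\mD$ whose closure separates $a$ from $b$ in $\overline\mD$. It must meet $C$ at some parameter $r_0\in[0,r^*]$. Then $r_0\geq\dist(y,C)$ and $f(y)+r_0e^{i\theta}\in f(C)$, which is the first claim.

For the second, fix $\theta$ and choose $y\in A$ with $f(y)\cdot e^{i\theta}=h_P(\theta)$. If $y\in\{a,b\}$, then $f(y)\in f(C)$. Otherwise the first claim applies.
\end{proof}

We next compare $K$ with $\p P$. The set $K\cap\p P$ contains the extreme points of $P$, so it has at least three points. Each component $\kappa$ of $K\setminus\p P$ is therefore a crosscut of the interior of $P$. One of the two resulting domains contains $\ins K$. We call the other one, $Z$, the \emph{pocket} of $\kappa$. The open arc $\Lambda$ of $\p P$ which bounds $Z$ does not meet $K$. Thus it contains no extreme point, and is the open segment between the endpoints of $\kappa$. We call it the \emph{lid} of $\kappa$.

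The set $A^\circ\cap f^{-1}(\kappa)$ is a single open arc if $f(a)\notin\kappa$. If $f(a)\in\kappa$, it consists of two open arcs, one ending at $a$ and the other at $b$. For an arc $I$, let $\ch(I)$ be the distance between its endpoints. A lid need not be contained in $U$, so the following estimate does not come directly from the Lipschitz property of $g$.

\begin{lemma}[Lids are long] \label{le5}
Let $\kappa$ be a component of $K\setminus\p P$, with a lid of length $\la$. Then $\la\geq\sum_I\ch(I)$, where $I$ runs over the one or two components of $A^\circ\cap f^{-1}(\kappa)$.
\end{lemma}

\begin{proof}
We have $\la\leq\ell/2<2$. The components of $\Lambda\cap U$ are open segments whose endpoints are not in $U$. Their images under $g$ are disjoint crosscuts $\sigma_j$ of $\mD$, with
\begin{equation} \label{3.6}
\sum_j\len\sigma_j\,\leq\,\la.
\end{equation}
In particular, the endpoints of $\sigma_j$ are not antipodal. Let $S_j$ be the domain bounded by $\sigma_j$ and the shorter arc of $\p\mD$ between these endpoints. Its perimeter is at most $(1+\pi/2)\len\sigma_j$, so the isoperimetric inequality gives
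\begin{equation} \label{3.7}
\sum_j\mL^2(S_j)\,\leq\,\frac{(1+\pi/2)^2}{4\pi}\,\la^2.
\end{equation}
The isoperimetric inequality for the union of $P$ and its reflection in $\Lambda$ gives
\begin{equation} \label{3.8}
\mL^2(Z)\,\leq\,\mL^2(P)\,\leq\,\frac{(4-\la)^2}{2\pi}.
\end{equation}

Fix a component $I$. For $y\in I$ and $N$ as in \eqref{3.5}, the open set $f(N)$ meets $Z$, and $Z\sub\out K$. If $N$ is small, the connected set $f(N\cap\mD)$ misses $\p Z$, and hence lies in $Z$. Since $I$ is connected, all these sets $N\cap\mD$ lie in one component $W$ of the open set $g(Z\cap U)$.

We have $\p W\cap\mD\sub\bigcup_j\sigma_j$. Near any point of $\sigma_j$, the set $g(Z\cap U)$ is exactly one of the two local sides of $\sigma_j$. Consequently, a crosscut $\sigma_j$ which meets $\p W$ is contained in $\p W$, and it does not meet the boundary of any other component of $g(Z\cap U)$.

We claim that
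\begin{equation} \label{3.9}
W\sub S_j\quad\text{for some $j$ with }\sigma_j\sub\p W.
\end{equation}
Suppose not. Given $z\in\mD\setminus\overline W$, follow a segment from $z$ towards a point of $W$ until it first meets $\overline W$. It arrives at some $\sigma_j\sub\p W$ from the side opposite to $W$, without having met $\sigma_j$ before. Hence $z\in S_j$. Thus $W$ and the $S_j$ cover $\mD$ up to a null set. As $\mL^2(W)\leq\mL^2(Z)$, the estimates \eqref{3.7}--\eqref{3.8} yield
\[
\pi^2\,\leq\,\frac{(4-\la)^2}{2}+\frac{(1+\pi/2)^2}{4}\,\la^2.
\]
The right hand side is convex in $\la$. It equals $8$ at $\la=0$ and $2+(1+\pi/2)^2<9$ at $\la=2$. This contradiction proves \eqref{3.9}.

By \eqref{3.9}, $I$ is contained in the shorter arc between the endpoints of $\sigma_j$. Therefore $\ch(I)\leq\len\sigma_j$. If there is only one component $I$, the lemma follows from \eqref{3.6}.

If there are two components $I_1,I_2$, it suffices to show that the associated sets $W_1,W_2$ differ, for then so do the crosscuts given by \eqref{3.9}. Suppose that $W_1=W_2$. Join a point $y_2\in I_2$ to a point $y_1\in I_1$ by a path $\beta$ through $W_1$, and return from $y_1$ to $y_2$ along $A^\circ$. This loop is contractible in the convex set $\mD\cup A^\circ$, whose image misses $\ins K$. So the image of the loop has winding number zero about the points of $\ins K$. On the other hand, $f\circ\beta$ is homotopic within $\overline Z$, with fixed endpoints, to the subarc of $\kappa$ through $f(a)$. The image of the loop is thus homotopic to $K$ in $\C\setminus\ins K$, and its winding number is $\pm1$. This is a contradiction.
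\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
The assertions about $a,b$ and $P$ are contained in Lemma \ref{le3}. Define $\Phi:K\to\p P$ to be the identity on $K\cap\p P$, and to map each component $\kappa$ of $K\setminus\p P$ homeomorphically onto its lid, respecting the endpoints. If $f(a)\in\kappa$, let $I_1,I_2$ be the two components of $A^\circ\cap f^{-1}(\kappa)$. By Lemma \ref{le5}, we may choose $\Phi$ on $\kappa$ so that the segments $\Phi(f(I_1))$ and $\Phi(f(I_2))$ have lengths at least $\ch(I_1)$ and $\ch(I_2)$ respectively.

Different components have different lids, so $\Phi$ is injective. It is continuous, since only finitely many components, and hence only finitely many lids, have diameter above any given positive number. A continuous injection between Jordan curves is onto, so $\Phi$ is a homeomorphism.

Let $\ga$ start at $\Phi(f(a))$ and set $T:=\{0,\ell\}\cup\ga^{-1}(K)$. The homeomorphism $\ga^{-1}\circ\Phi\circ f:A^\circ\to(0,\ell)$ extends to a homeomorphism $A\to[0,\ell]$. We label $a,b$ so that $a$ corresponds to $0$. Let $x$ be the inverse of this homeomorphism on $T$, and extend $x$ affinely to each component of $[0,\ell]\setminus T$. Then $x$ is continuous, (A) holds, and
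\begin{equation} \label{3.10}
f(x(s))\,=\,\ga(s)\qquad\text{for }s\in T\cap(0,\ell).
\end{equation}

By Lemma \ref{le5} and the choice of $\Phi$, the map $x$ is $1$-Lipschitz on each component of $[0,\ell]\setminus T$. If $s,s'\in T$ are close to a point of $T\cap(0,\ell)$, then \eqref{3.10} and local expansion give
\[
|x(s)-x(s')|\,\leq\,|\ga(s)-\ga(s')|\,\leq\,|s-s'|.
\]
Splitting a short interval at its first and last points in $T$, if it has any, we see that $x$ is locally $1$-Lipschitz on $(0,\ell)$. Hence it is $1$-Lipschitz on $[0,\ell]$.

Finally, (B) follows from Lemma \ref{le4}. For $s\in T\cap(0,\ell)$ we use \eqref{3.10}. For $s\in\{0,\ell\}$ we use $\dist(x(s),C)=0$ and $h_{f(C)}\geq h_P$.
\end{proof}

\section{The multiplier for the $L^\infty$ problem} \label{Section4}

We are now ready to construct, for an arbitrary competitor, the counterpart of the measure $\mu$ in \eqref{1.5}. By a \emph{convex arc} we mean a segment or a subarc of the boundary of a compact convex set. Only the constraints enter the next result; no upper bound on the stretching is assumed.

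\begin{theorem}[An arc stretched by more than $2$] \label{th6}
Let $\Om$ be a disc or a half-plane, and let $f:\Om\to\C$ be locally expanding and not injective. Then there is a convex arc $C\sub\Om$, with distinct endpoints identified by $f$, such that
\begin{equation} \label{4.1}
\len f(C)\,>\,2\len C.
\end{equation}
In particular, if $f\in\mX(\Om)$, if $\mu$ is normalised arc length on $C$, and if $\p_\tau$ is the derivative along $C$, then
\begin{equation} \label{4.2}
\E_\infty(f)\,\geq\int|\p_\tau f|\dd\mu\,>\,2.
\end{equation}
\end{theorem}

We first reduce the theorem to the setting of Section \ref{Section3}. Any two points of a half-plane lie in a disc contained in it, so we may assume that $\Om$ is a disc, with centre $z_0$ and radius $\rho_0$. Let $\rho$ be the supremum of the radii of the concentric open discs on which $f$ is injective. Then $0<\rho<\rho_0$, and $f$ is injective on the open disc of radius $\rho$. It is not injective on the closed one, because a local homeomorphism which is injective on a compact set is injective on a neighbourhood of that set. Replacing $f$ by $z\mapsto f(z_0+\rho z)/\rho$, we may assume \eqref{3.1}.

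If \eqref{3.3} fails, then $C=[a,b]$ satisfies \eqref{4.1}. So we may also assume \eqref{3.3}. We take $A,P,\ga,T,x$ from Theorem \ref{th2} and use the notation \eqref{2.1}.

\begin{lemma}[Choice of the radii] \label{le7}
There exist $c\in\R$ and a function $d$, differing from $d_c$ by a constant, such that
\begin{equation} \label{4.3}
\max_{s\in T}\big(d(s)-|x(s)-a|\big)\,=\,0\,=\,\max_{s\in T}\big(d(s)-|x(s)-b|\big).
\end{equation}
\end{lemma}

\begin{proof}
The functions
\[
\omega_a(c):=\max_{s\in T}\big(d_c(s)-|x(s)-a|\big),\qquad\omega_b(c):=\max_{s\in T}\big(d_c(s)-|x(s)-b|\big)
\]
are continuous in $c$. Recall that $|x(s)-a|\leq s$ and $|x(s)-b|\leq\ell-s$. If $c\leq\inf\Theta-\pi/2$, then $d_c(s)=-s$, whence $\omega_a(c)=0$ and $\omega_b(c)\leq-|a-b|$. If $c\geq\sup\Theta+\pi/2$, then $d_c(s)=s$, whence $\omega_b(c)=\ell$ and $\omega_a(c)\leq\ell-|a-b|$. So $\omega_a(c)=\omega_b(c)$ for some $c$, and we take $d:=d_c-\omega_a(c)$.
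\end{proof}

\begin{remark}
The formula for $d_c$ is itself a Kuhn-Tucker condition, and this is how it was found. Among the functions with $|d'|\leq1$ and with the same increment $d(\ell)-d(0)$, the function $d_c$ minimises
\[
\int_0^\ell\Big(\sqrt{1-(d')^2}+d'\arcsin d'+\Theta\,d'\Big)\dd s.
\]
The number $c$ is the multiplier of the equality constraint, and the truncation in \eqref{2.1} comes from the bound on $d'$. We shall not need this fact.
\end{remark}

After a rigid motion of the domain, we may assume that $a,b\in\R$ and that $A^\circ$ lies below the real axis. We keep the symbol $\mD$ for the moved disc. Let $H$ be the closed upper half-plane, and let a star denote reflection in $\R$. For $s\in T^+:=\{s\in T:d(s)\geq0\}$, let $B_s$ be the closed disc with centre $x(s)$ and radius $d(s)$. We define
\begin{equation} \label{4.4}
E\,:=\,\conv\bigcup_{s\in T^+}\big(B_s\cap B_s^*\big).
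\end{equation}
This set is compact, convex and symmetric about $\R$, and it contains $a$ and $b$ by \eqref{4.3}. We put $C:=\p E\cap H$.

\begin{lemma}[The arc] \label{le9}
The set $C$ is a convex arc in $\overline\mD$ joining $a$ to $b$, and
\begin{equation} \label{4.5}
2\len C=\int_0^{2\pi}h_E\dd\theta,\qquad\dist(x(s),C)\geq d(s)\quad\text{for all }s\in T.
\end{equation}
\end{lemma}

\begin{proof}
Let $s\in T^+$. Since $\operatorname{Im}x(s)\leq0$, we have $B_s\cap H=B_s\cap B_s^*\cap H$, and likewise for the open discs. Since $A$ is the shorter arc, $\operatorname{Re}x(s)\in[a,b]$. By \eqref{4.3},
\begin{equation} \label{4.6}
d(s)\,\leq\,\min\big\{|x(s)-a|,\,|x(s)-b|\big\}\,=\,\dist\big(x(s),\p\mD\cap H\big).
\end{equation}
The equality holds because the distance from a point of a circle to an arc not containing it is attained at an endpoint of the arc.

It follows that $B_s\cap\R\sub[a,b]$. We claim also that $B_s\cap H\sub\overline\mD$. If the interior of $B_s$ misses $H$, then $B_s\cap H\sub[a,b]$. Otherwise its intersection with $H$ is convex, contains the point $\operatorname{Re}x(s)$ of $\mD$, and misses $\p\mD$ by \eqref{4.6}. So it lies in $\mD$, and the claim follows by taking closures.

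Let $E'$ be the convex hull of the sets $B_s\cap H$, $s\in T^+$. Then $E'\sub\overline\mD$ and $E'\cap\R=[a,b]$. Each $B_s\cap H$ contains the vertical segment from any of its points down to $\R$, and hence so does $E'$. Therefore $E'\cup(E')^*$ is convex and equals $E$. Thus $E\cap H\sub\overline\mD$ and $E\cap\R=[a,b]$.

If $E$ has no interior points, then $C=E=[a,b]$. Otherwise $C$ is the upper half of the convex curve $\p E$. In both cases the first relation in \eqref{4.5} is Cauchy's formula. Finally, a point of $H$ at distance less than $d(s)$ from $x(s)$ is an interior point of $B_s\cap B_s^*$, hence of $E$, and so does not belong to $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th6}]
Let $|\psi|<\pi/2$ and $s=s_c(\psi)$. Since $\Theta$ is constant on each component of $[0,\ell]\setminus T$, we have $s\in T$. If $0<s<\ell$, then $e^{i(c+\psi)}$ is an outer normal to $P$ at $\ga(s)$, and
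\[
e^{i(c+2\psi)}\cdot e^{i(c+\psi)}\,=\,\cos\psi\,>\,0.
\]
So the open ray from $\ga(s)$ in the direction $e^{i(c+2\psi)}$ misses $P$. Hence \eqref{3.4} holds with $\theta=c+2\psi$ in every case. Lemma \ref{le9}, Theorem \ref{th1} and \eqref{3.4} now give
\begin{align}
2\len C\,&=\int_0^{2\pi}h_E\dd\theta\nonumber\\
&\leq\int_0^{2\pi}\max_{s\in[0,\ell]}\Big(x(s)\cdot e^{i\theta}+d(s)\Big)\dd\theta\label{4.7}\\
&\leq\,2\int_{-\pi/2}^{\pi/2}\Big(\ga(s_c(\psi))\cdot e^{i(c+2\psi)}+d(s_c(\psi))\Big)\dd\psi\nonumber\\
&\leq\,2\int_{-\pi/2}^{\pi/2}\Big(\ga(s_c(\psi))\cdot e^{i(c+2\psi)}+\dist\big(x(s_c(\psi)),C\big)\Big)\dd\psi\label{4.8}\\
&\leq\,2\int_{-\pi/2}^{\pi/2}h_{f(C)}(c+2\psi)\dd\psi\nonumber\\
&=\int_0^{2\pi}h_{f(C)}\dd\theta\ \leq\ \len f(C).\nonumber
\end{align}
The last step uses the constraint $f(a)=f(b)$, which makes $f(C)$ a closed curve.

It remains to show that one of the inequalities is strict. Suppose first that $T^+$ contains a point $s_1\in(0,\ell)$. If $h_E(\pi/2)>0$, we choose $s_1$ so that $h_E(\pi/2)=\operatorname{Im}x(s_1)+d(s_1)$; this is possible because $d(0),d(\ell)\leq0$. Since $\operatorname{Im}x(s_1)<0$, whether or not $h_E(\pi/2)$ vanishes we obtain
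\[
h_E(-\pi/2)\,=\,h_E(\pi/2)\,<\,-\operatorname{Im}x(s_1)+d(s_1).
\]
So the continuous integrands compared in \eqref{4.7} differ at $\theta=-\pi/2$, and \eqref{4.7} is strict.

Suppose instead that $d<0$ on $T\cap(0,\ell)$. Equality in \eqref{4.8} would force $s_c(\psi)\in\{0,\ell\}$ for a.e.\ $\psi$. As $\ga(0)=\ga(\ell)$, the integral in \eqref{4.8} would then vanish, which contradicts $\len C>0$. This proves \eqref{4.1}.

If $f\in\mX(\Om)$ and $\E_\infty(f)<\infty$, then $f$ is Lipschitz on the convex set $\Om$ with constant $\E_\infty(f)$. So \eqref{4.2} follows from \eqref{4.1}.
\end{proof}

\section{The sharp injectivity theorem} \label{Section5}

In this last section we return to $(m,M)$-isometries and to the constant \eqref{1.2}.

\begin{theorem}[John's constant in the plane] \label{th10}
Let $\Om$ be a disc or a half-plane.

\smallskip

\noindent{\rm(A)} Every $(m,M)$-isometry $f:\Om\to\C$ with $M\leq2m$ is injective, and
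\begin{equation} \label{5.1}
|f(x)-f(y)|\,>\,\frac{2m-M}{3}\,|x-y|\qquad\text{for all }x\neq y\text{ in }\Om.
\end{equation}

\noindent{\rm(B)} If $M>2m$, there is a smooth $(m,M)$-isometry of $\Om$ which is not injective.

\smallskip

\noindent Consequently, $\J(\Om)=2$ and $L(\Om)=\sqrt2$.
\end{theorem}

\begin{proof}
(A) The map $f/m$ is locally expanding, and it multiplies the length of every path by at most $M/m\leq2$. By Theorem \ref{th6} it is injective.

The estimate follows by a linear perturbation. Fix $x\neq y$, set $\zeta:=(f(x)-f(y))/(x-y)\in\C$, and suppose that $|\zeta|\leq(2m-M)/3$. Then $|\zeta|<m$, and $z\mapsto f(z)-\zeta z$ is an $(m-|\zeta|,M+|\zeta|)$-isometry with
\[
M+|\zeta|\,\leq\,2\big(m-|\zeta|\big).
\]
It takes the same value at $x$ and $y$, contrary to what we have just proved.

(B) This is the classical example. After a similarity, we may assume that $\Om$ is $\{|z-1|<1\}$ or $\{\operatorname{Re}z>0\}$. Let $k:=M/m>2$, and let $F_k$ be given by \eqref{1.3} with $|\theta|<\pi/2$. The singular values of $\mathrm DF_k$ are $1$ and $k$, so $mF_k$ is an $(m,M)$-isometry. For small $r>0$, the points $re^{\pm i\pi/k}$ lie in $\Om$ and have the same image.
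\end{proof}

The linear rate in \eqref{5.1} is optimal as $M\to2m$. Indeed, let $k=M/m\leq2$. As $\theta\to\pi/2$, the difference quotient of $mF_k$ at the points $re^{\pm i\theta}$ tends in modulus to $m\sin(k\pi/2)\leq\frac\pi2(2m-M)$.

\begin{corollary}[Discs are the most rigid domains] \label{cor11}
Among all simply connected domains $\Om\subsetneq\C$, the constant $L(\Om)$ attains its maximum, $\sqrt2$, at discs and half-planes.
\end{corollary}

\begin{proof}
The largest disc in $\Om$ with a given centre has a point of $\p\Om$ on its boundary. After a similarity, this point is $0$ and the disc is $\{|z-1|<1\}$. As $\Om$ is simply connected and omits $0$, the argument extends continuously from the disc to $\Om$. So $F_k$ is a $(1,k)$-isometry of $\Om$, and it is not injective for $k>2$. Hence $\J(\Om)\leq2$, and Theorem \ref{th10} gives equality for discs and half-planes.
\end{proof}

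\end{document}
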